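# Exact critical exponents of a boundary-induced phase transition into an absorbing state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine rigorously the critical decay exponents of a one-dimensional system of freely diffusing particles whose boundary site evolves as a contact process. At the transition the boundary density decays as $t^{-1/2}$, the mean particle number has exponent zero, and the survival probability decays as $t^{-1/6}$. An external field $h$ induces a density $h^{1/3}$. These laws hold up to subpolynomial factors, for every diffusion constant, and without any scaling hypothesis.

Absorbing phase transitions in low dimensions are dominated by fluctuations, and their exponents are usually known only from simulations or perturbation theory. A particularly simple transition of this kind is driven by one reactive site coupled to a diffusive bulk. Deloubrière and van Wijland [1] studied it by field theory. Barato and Hinrichsen [2] simulated a version with a contact process at the boundary. They found a density exponent $\alpha=0.50(1)$, a nearly constant particle number, and a survival exponent $\delta=0.15(2)$, well below the mean-field value $1/4$.

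Later work [3,4] refined the estimate to $\delta=0.165(3)$ and conjectured $\delta=1/6$ and a field response $h^{1/3}$, assuming scaling and an adiabatic response to the bulk. Burov and Kessler [5] instead reported simulations in which $\delta$ varies continuously with the diffusion constant. To our knowledge none of these exponents has been proved. The closest rigorous results are Hutchcroft's theorems on undirected long-range percolation [6–8], from which we borrow several ideas. There a large cluster is large as seen from any of its points. In a directed model a point with many descendants may have few ancestors, so a different argument is needed.

Here we prove the conjectured values for the version with non-interacting bulk particles. This is the approximation behind the single-site process of [2], taken in continuous time. The new step shows that an oversized cluster, combined with a time-reversed copy of itself, would make the process supercritical.

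***Definition of the model:*** Site $0$ of the chain $0,1,2,\ldots$ holds at most one particle. While occupied, it sends new particles to site $1$ at rate $\lambda$ and becomes empty at rate $1$. Bulk particles perform independent symmetric random walks with hopping rate $w>0$. A particle jumping to site $0$ occupies it if it is empty, and is lost otherwise, as in [5].

The bulk enters only through the return-time density $f(t)=e^{-wt}I_1(wt)/t$. We use only that
$$c(1+t)^{-3/2}\le f(t)\le C(1+t)^{-3/2},\tag{1}$$
and write $\bar f(t)=\int_t^\infty f$.

Start from a single particle at site $0$. Let $\rho_0(t)$ be the probability that this site is occupied, $N(t)$ the number of particles, and $P_s(t)=P(N(t)>0)$. Let $\lambda_c$ be the infimum of the rates for which $P_s(\infty)>0$. Finally, let $F(h)$ be the stationary boundary density when site $0$ is also activated spontaneously at rate $h$.

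**Theorem.** *We have $0<\lambda_c<\infty$. At $\lambda=\lambda_c$, as $t\to\infty$ and $h\to0$,*
$$\rho_0(t)=t^{-1/2+o(1)},\qquad 1\le\langle N(t)\rangle\le t^{o(1)},$$
$$P_s(t)=t^{-1/6+o(1)},\qquad F(h)=h^{1/3+o(1)}.$$
*This holds for every return-time density satisfying (1). If the random walks start from a homogeneous Poisson state and site $0$ is occupied, the boundary density is $t^{-1/6+o(1)}$.*

We write $\lesssim$ for inequality up to a constant. At a large time scale $r$ we put $k=\lceil\log^2r\rceil$ and write $\lessapprox$ for inequality up to a power of $k$. An event holds *with overwhelming probability* (w.o.p.) if its failure probability decays faster than any power of $r$.

***Relation to a non-Markovian process:*** Mark the time axis with a Poisson process of *crosses* of rate $1$. Add an independent Poisson process of *arrows* $(u,v)$, $u<v$, of intensity $\lambda f(v-u)\,du\,dv$. A *path* moves forward along the axis and along arrows. It may start at a cross but may not run into one.

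The *cluster* $K(x)$ is the set of times reached by paths from $x$. It is the set of occupation times of site $0$ generated by a seed at time $x$. Its *mass* $|K(x)|$ is its Lebesgue measure. Put
$$K_t=K(0)\cap[0,t],\qquad \chi_t=E|K_t|=\int_0^t\rho_0.$$
The law of the marks is invariant under time reversal.

A cluster is a union of intervals. Keeping only the arrows that start an interval turns it into a binary tree, or into a forest of disjoint trees if there are several starting points. A *subtree* consists of a point of a tree and its descendants.

*Sources* and *sinks* are further independent Poisson sets of times. An event is *increasing* if it is preserved by adding arrows, sources or sinks and by deleting crosses. We use three standard facts [9,10]:

- **Harris inequality.** An increasing and a decreasing event are negatively correlated.
- **BK inequality.** The probability that increasing events occur on disjoint sets of paths is at most the product of their probabilities.
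- **Mecke formula.** The expectation of a sum over Poisson points is the intensity integral of the expectation with those points added.

We also need two observations.

*Restarting.* Let $\mathcal F_t$ be generated by the crosses, sources and arrows lying entirely in $(-\infty,t]$. Given $\mathcal F_t$, the arrows leaving a cluster $K$ by time $t$ and landing later form a fresh source of intensity
$$H_t(v)=\lambda\int_{K\cap(-\infty,t]}f(v-u)\,du,\qquad v>t.$$
The same holds at stopping times. Put $\tilde n_t=\int H_t$ and $n_t=\tilde n_t+1_{\{t\in K\}}$, so that $\langle N(t)\rangle=En_t$ for a seed. For a cluster started in $[0,\infty)$ and $r\ge1$, (1) gives
$$\int_0^r n_t\,dt\le C_0\,r^{1/2}\,|K\cap[0,r]|.\tag{2}$$

*Spreading.* A source of intensity $\nu$ meets an independent stationary set $B$ with probability $E[1-e^{-\nu(B)}]$. This is concave in $\nu$ and invariant under shifts. Hence averaging $\nu$ over shifts can only increase it, and multiplying $\nu$ by $A\ge1$ increases it by at most a factor $A$. A fixed starting point can be replaced by a unit atom of $\nu$ at the cost of a factor $2$.

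***Finite-size criteria:*** Let $\Phi_r(h,g)$ be the probability that sources of intensity $h$ connect to sinks of intensity $g$ within $[0,r]$. It is concave in each argument, and symmetric by time reversal.

**Lemma 1.** *We have $0<\lambda_c<\infty$. At $\lambda_c$ we have $\langle N(t)\rangle\ge1$ for all $t$, and*
$$\Phi_r(h,g)\lesssim r\,(hg)^{2/3}\qquad(r\ge1).\tag{3}$$

*Proof.* A union bound over the particles present at time $t$ gives $P_s(\infty)\le\langle N(t)\rangle P_s(\infty)$. So $\langle N(t)\rangle<1$ implies extinction. This condition holds for small $\lambda$ and is open in $\lambda$. Thus $\lambda_c>0$, and $\langle N(t)\rangle\ge1$ at $\lambda_c$.

Next suppose that $\Phi_r(h,g)>1/2$. Divide time into blocks $I_i$ of length $r$, and put $Y_i=1-\exp(-g|K(0)\cap I_i|)$. By (1), block $i$ receives a source of intensity at least $hS_i$, where
$$S_i=A\sum_{l<i}(i-l)^{-3/2}Y_l,\qquad A=\frac{c\lambda}{hg\,r^{3/2}}.$$
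By concavity, $E[Y_i\mid\text{past}]\ge p_i:=\frac12(1-e^{-S_i})$.

Consider directed percolation on $\mathbb Z$ with site probability $1/2$ and bond probabilities $1-\exp(-An^{-3/2})$. Newman and Schulman [11] proved that directed site-bond percolation occurs if the bond probabilities are at least $cn^{-s}$ with $s<2$, and the site and nearest-neighbor probabilities are close enough to $1$. Group the sites into long intervals and keep one open site in each interval that has one. Their theorem then shows that our model percolates for large $A$.

Let $\mathcal I$ be the set of open sites that start an infinite path. With $E'$ averaging over this percolation, put
$$V_i=1-E'\exp\Big(-A\sum_{l\le i<v,\ v\in\mathcal I}Y_l\,(v-l)^{-3/2}\Big).$$
Then $V_i$ is concave and increasing in $Y_i$, and
$$V_{i-1}=p_iV_i|_{Y_i=1}+(1-p_i)V_i|_{Y_i=0}.$$
So $V_i$ is a bounded submartingale with $EV_0>0$. It tends to zero on extinction, so the process survives with positive probability.

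Taking $r=1$, $h=g$ large and then $\lambda$ large gives $\lambda_c<\infty$. The criterion is also open in $\lambda$. Hence at $\lambda_c$ we have $\Phi_L(h,g)\le1/2$ for $L=(c'/hg)^{2/3}$, whenever $L\ge1$. For $r\le L$, independence gives $(1-\Phi_r)^{\lfloor L/r\rfloor}\ge1/2$, which proves (3). For $r>L$ the bound is trivial. ∎

From now on $\lambda=\lambda_c$. Lemma 1 and (2) give
$$\chi_r\gtrsim r^{1/2},\tag{4}$$
the analogue of a bound of Bäumler and Berger [12].

Let $X$ be the mass generated in $[0,r]$ by a source on $[0,\infty)$ of total intensity $n$. Add sinks of intensity $1/x$ and spread the source over shifts in $[0,r]$. This gives
$$P(X\ge x)\le2\Phi_{3r}(n/r,1/x)\lesssim(nr^{1/2}/x)^{2/3}.\tag{5}$$

***Fluctuations of the cluster mass:*** Let $M_r$ be the smallest median of
$$Z_r=\sup_{x\in[0,r]}|K(x)\cap[0,r]|.$$
It is nondecreasing in $r$, and the supremum is attained at $0$ or at a cross. Part (a) below adapts Hutchcroft's universal tightness theorem [6].

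**Lemma 2.**

(a) *For every integer $q\ge1$, $P(Z_r\ge4qM_r)\le2^{-q}$.*

(b) *Take a source of total intensity $n$ and a number $m>0$. W.o.p., every family of disjoint trees in $[0,r]$, rooted at source points and each of mass at most $m$, has total mass at most $k(Cnr^{1/2}+m)$.*

(c) *Let $4\le j\le r$ and $m>0$. W.o.p. the following holds for every tree in $[0,r]$. If each subtree starting at least $j/4$ after the root has mass at most $m$, then the tree has mass*
$$\lesssim k^2(r/j)^{1/2}M_j+km.$$

*Proof.* (a) Following the heavier branch of a binary tree of mass at least $4M_r$, we find a subtree of mass in $[2M_r,4M_r]$. Remove it and repeat. If $Z_r\ge4qM_r$, this yields $q$ disjoint witnesses for $Z_r>M_r$, and BK applies.

(b) By (5), $P(X\ge x)\le1/2$ for $x=Cnr^{1/2}$. A family of total mass above $k(x+m)$ contains $k$ disjoint subfamilies of mass at least $x$. By BK this has probability at most $2^{-k}$.

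(c) Let $x$ be the last integer or cross not later than the root. The tree lies in $K(x)$. The expected number of candidates for $x$ is $O(r)$, so it suffices to treat a fixed one.

W.o.p. $|K(x)\cap[x,x+j]|\le4kM_j$. By (2) there is then a first time $T\in[x+j/2,x+j]$ with $n_T\le CkM_jj^{-1/2}$. After $T$ the tree splits into subtrees of mass at most $m$. These are rooted at $T$ or at points of the source $H_T$, so (b) applies. ∎

By (a) and (4), $r^{1/2}\lesssim M_r\le r$. Taking $r=5j/4$ and $m=4kM_j$ in (c) gives
$$M_{5r/4}\lessapprox M_r.\tag{6}$$

Now apply (a) and (b) to the mass $X$ generated by a source of intensity $1/a$ on $[0,2r]$. By time reversal, $EX\ge rE[1-e^{-|K_r|/a}]$. Together with (6), this gives for every $a>0$
$$E\min(|K_r|,a)\lessapprox r^{1/2}+aM_r/r.\tag{7}$$

***Roots of large clusters:*** Fix $\eta\in(0,1/10)$, and call the powers of $5/4$ *scales*. A scale $r$ is *fast* if
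$$M_r\,r^{-1/2-\eta}\ge M_j\,j^{-1/2-\eta}\quad\text{for all scales }j\le r.$$
At a fast scale, large clusters must arise by merging, and so they have many possible roots. Define
$$R_r=\{v\in[0,r]:|K(v)\cap[0,r]|\ge M_r/k^3\}.$$

**Lemma 3.** *For every sufficiently large fast scale $r$,*
$$P\big(|R_r|\ge r^{3/2-2\eta}/M_r\big)\ge1/3.$$

*Proof.* Let $j$ be the largest scale not exceeding $r^{1-\eta}$, and put $m=M_r/k^3$. Since $r$ is fast, the bound in Lemma 2(c) is at most $M_r/(k+1)$.

Let $G$ be the event that the conclusion of Lemma 2(c) holds, that $M_r\le Z_r\le4kM_r$, and that $|R_r|<r^{3/2-2\eta}/M_r$. Since $P(Z_r\ge M_r)\ge1/2$, it suffices to show that $P(G)\to0$.

Lay down a grid of spacing $j/4$ with an independent uniform offset. Let $J(x)$ be the total intensity of potential arrows from $K(x)$ to $R_r$ that pass over a grid point. Write $d_+$ and $d_-$ for the distances to the next and the previous grid point. By (1),
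$$J(x)\lesssim\int_{K(x)\cap[0,r]}d_+^{-3/4}\ \int_{R_r}d_-^{-3/4}.$$
On $G$, let $x$ attain $Z_r$. Apply Markov's inequality to each factor. For at least three quarters of the offsets,
$$J(x)\lesssim Z_r|R_r|j^{-3/2}\lesssim kr^{-\eta/2}.$$
A grid point lies in $R_r$ for only a fraction $O(|R_r|/j)=O(r^{-\eta})$ of the offsets. So for at least half of the offsets, $J(x)\le1/2$ and no grid point lies in $R_r$. Fix such an offset.

Call an arrow of the tree of $x$ *eligible* if it passes over a grid point and the subtree at its head has mass at least $m$. Remove the subtree at the latest eligible head. It contains no subtree of mass at least $m$ starting $j/4$ or more after its root. Indeed, the path to such a subtree would contain either a grid point of $R_r$ or a later eligible arrow. So the removed mass is at most $M_r/(k+1)$. If no arrow is eligible, the same bound holds for the whole remaining tree.

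We can therefore make $k$ successive removals. Order the corresponding arrows $e_1,\ldots,e_k$ by their heads. Each head remains in $R_r$ when all $k$ arrows are deleted. The tail of $e_i$ remains in $K(x)$ when $e_i,\ldots,e_k$ are deleted.

For fixed $x$, count such sequences on the decreasing event $J(x)\le1/2$, using the Mecke formula. Integrate over $e_k$, then $e_{k-1}$, and so on. Each integral is at most $1/2$, so the expected count is at most $2^{-k}$. Summing over the candidates for $x$ gives $P(G)\lesssim r2^{-k}$. ∎

***Branching off a path:*** Fix a large fast scale $r$ and a scale $\ell\in[r^{1/3},r]$. Put
$$a=r^{3/2}/M_r,\qquad g=k^4/M_r.$$
Place sinks with intensity $g$, and let $B$ be the stationary set of times $v$ that reach a sink in $[v,v+r]$. Let $\nu$ have density $M_\ell(\ell+v)^{-3/2}$ on $[0,2r]$, and define
$$s=\min(1,gM_\ell)+E[1-e^{-\nu(B)}].$$
Thus $s$ measures the chance that a burst of mass $M_\ell$ and duration $\ell$ leads to a sink. To bound it from below we look for a second branch along a path, in the spirit of Aizenman and Barsky [13].

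**Lemma 4.** $s\gtrapprox r^{-2\eta}(\ell/r)^{1/2}$.

*Proof.* Let $\Omega$ be the decreasing event that $|B\cap[0,2r]|\le k^5a$ and that $|K(v)\cap[v,v+\ell/2]|\le4kM_\ell$ for all $v\in[0,r]$. By the time reversal of (5) and by Lemma 2(a), $P(\Omega)\to1$.

Let $Q(x)$ be the probability that $\Omega$ holds and $x$ reaches at least two sinks in $[0,r]$. Given the arrows and crosses, each point of $R_r$ reaches two such sinks with probability at least $1-(1+k)e^{-k}$. Lemma 3 therefore gives
$$\int_0^rQ(x)\,dx\gtrsim ar^{-2\eta}.\tag{8}$$

Order all potential paths lexicographically by the endpoints of their segments. Let $\gamma_x$ be the first existing path from $x$ to a sink in $[0,r]$. Divide time into blocks of length $\ell/4$. Let $\#\gamma_x$ be the number of blocks that $\gamma_x$ visits, or zero if there is no such path. We claim that
$$Q(x)\lesssim ks\,E[\#\gamma_x;\Omega].\tag{9}$$

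Apply the Mecke formula to the sum over paths $\gamma$. Given that $\gamma$ exists, the configuration is obtained from an unconditioned one, $\omega$, by adding the arrows and the sink of $\gamma$ and deleting the crosses on $\gamma$. The event $D_\gamma$ that $\gamma$ is first and $\Omega$ holds is decreasing in $\omega$.

A path to a second sink has a last point on $\gamma$, lying in some block $I=[t,t+\ell/4)$. This sink thus belongs to the cluster of the set $\gamma\cap I$ in $\omega$. On $D_\gamma$ that cluster has mass at most $4kM_\ell$ up to time $t+\ell/2$. By (2), there is a first time $T\in[t+\ell/4,t+\ell/2]$ at which its mass so far is at most $4kM_\ell$ and $n_T\le CkM_\ell\ell^{-1/2}$.

Restrict the source at time $T$ to the next $r$ time units, and spread it over shifts in $[0,\ell]$. With time measured from $T$, the result is at most $Ck\nu$. So, given $\mathcal F_T$, the cluster contains a sink in $[0,r]$ with probability $\lesssim ks$. By the Harris inequality for the variables not in $\mathcal F_T$, this event and $D_\gamma$ occur together with probability $\lesssim ksP(D_\gamma)$. Summing over $I$ and integrating over $\gamma$ proves (9).

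It remains to count blocks. A path enters a new block either along the axis at a block boundary $u=v$, or by an arrow $(u,v)$ passing over a boundary. There are $O(r/\ell)$ boundaries, and such arrows have total intensity $O(r\ell^{-1/2})$.

On $\Omega$, the points $x$ whose path uses a given crossing lie in $B$ and in the backward cluster of $u$. Their measure is bounded by a function of the past of $u$ with mean $E\min(|K_r|,k^5a)$. By (7), this mean is $\lessapprox r^{1/2}$.

The crossing can be used only if $v\in B$ and $|B\cap[v,v+r]|\le k^5a$. This event depends only on the future of $v$. The points $v\in[0,r]$ with this property have measure at most $k^5a$, so by stationarity it has probability at most $k^5a/r$. Hence
$$\int_0^rE[\#\gamma_x;\Omega]\,dx\lessapprox a+r\ell^{-1/2}\cdot r^{1/2}\cdot\frac ar\lesssim a\,(r/\ell)^{1/2}.$$
Combining this with (8) and (9) proves the lemma. ∎

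***The largest cluster:*** We now come to the central estimate.

**Proposition 5.** $M_r\le r^{3/4+o(1)}$.

*Proof.* Suppose that $D=\limsup\log M_r/\log r>3/4$, and take $\eta<D-3/4$. There are arbitrarily large scales $r$ at which $M_rr^{-(D-\eta)}$ sets a record and exceeds $1$. These scales are fast. Fix one, with $a$ and $g$ as above. Note that $M_j\lesssim j^{D+\eta}$ for all $j\ge1$.

Put $\ell_0=a^{1/(D+\eta)}$, which lies in $[r^{1/3},r]$. Let $\ell\le r$ be the first fast scale with $\ell\ge\ell_0$. Among the scales $j<\ell$, the maximum of $M_jj^{-1/2-\eta}$ is attained at a fast scale, which must lie below $\ell_0$. With (6), this gives
$$M_\ell\lessapprox a\,(\ell/\ell_0)^{1/2+\eta}.\tag{10}$$

Let $K$ be the cluster of a source of intensity $g$ on $[0,r]$, and put $X=|K\cap[0,r]|$. Time reversal and Lemma 3 give
$$E\min(1,X/a)\ge\Phi_r(g,1/a)=\Phi_r(1/a,g)\gtrsim r^{-2\eta}.\tag{11}$$
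So a very weak source produces mass $a$ with appreciable probability. We use this mass to ignite a large cluster.

Cover $[0,r]$ by consecutive blocks $I_i$ of length $\ell$. Let $A_i$ be the event that an arrow from $K\cap I_i$ lands in the copy of $R_\ell$ belonging to $I_{i+1}$. It is determined at the end of $I_{i+1}$. By (1) and Lemma 3, its conditional probability at the end of $I_i$ satisfies
$$p_i\gtrsim r^{-2\eta}\min(1,|K\cap I_i|/M_\ell).$$
Let $\tau$ be the first index for which $A_i$ occurs. Then
$$P(\tau<\infty)=E\sum_{i\le\tau}p_i\ge E\min\Big(1,\sum_ip_i\Big)-P(\tau<\infty).$$
Hence (11) gives
$$P(\tau<\infty)\gtrsim r^{-4\eta}\min(1,a/M_\ell).$$

At the end of $I_{\tau+1}$, the cluster has mass at least $M_\ell/k^3$ in that block. With time measured from this moment, its source dominates $ck^{-3}\nu$. So it reaches a sink before time $6r$ with conditional probability $\gtrapprox s$. Lemma 4 and (10) now yield
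$$\Phi_{6r}(g,g)\gtrapprox r^{-6\eta}\min(1,a/M_\ell)(\ell/r)^{1/2}\gtrapprox r^{-7\eta}(\ell_0/r)^{1/2}.$$

On the other hand, (3) gives $\Phi_{6r}(g,g)\lessapprox rM_r^{-4/3}$. Compare exponents, letting $r\to\infty$ and then $\eta\to0$:
$$\frac{3}{4D}-1\le1-\frac{4D}{3}.$$
But $x+1/x>2$ for $x=4D/3>1$, a contradiction. ∎

***Seed initial state at criticality:*** Take $a=4kM_r$ in (7). With Lemma 2(a), Proposition 5 and (4), we obtain
$$\chi_r=r^{1/2+o(1)}.\tag{12}$$
To pass to pointwise bounds we separate long and short arrows, as in [7].

For the lower bound, consider $K_{t/3}$ and the backward cluster of $t$ within $[2t/3,t]$. They are independent, and w.o.p. both have mass at most $t^{3/4+\eta}$. One arrow between them connects $0$ to $t$. Therefore
$$\rho_0(t)\gtrsim t^{-3/2-2\eta}\chi_{t/3}^2\gtrsim t^{-1/2-2\eta}.$$

For the upper bound, call an arrow *short* if its length is at most $\ell=t^{1-\eta}$. By the Mecke formula, a path from $0$ to $t$ containing a longer arrow exists with probability $\lesssim\ell^{-3/2}\chi_t^2=t^{-1/2+3\eta/2+o(1)}$.

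Let $m(T)$ be $\rho_0(T)$ plus the expected number of short arrows from $K(0)$ passing over $T$. With $L=t^{1-\eta/2}$, we have $\int_0^{2L}m(T)\,dT\lesssim\ell^{1/2}\chi_{2L}=o(L)$. So $m(T)\le1/2$ for some $T\in[L,2L]$. Restarting repeatedly, a path using only short arrows reaches beyond $i(T+\ell)$ with probability at most $2^{-i}$. Such paths are therefore negligible.

Since $\eta$ is arbitrary, $\rho_0(t)=t^{-1/2+o(1)}$. It follows that
$$\langle N(t)\rangle=\rho_0(t)+\lambda\int_0^t\rho_0(u)\bar f(t-u)\,du=t^{o(1)}.$$

The critical process also dies out. Its conditional extinction probability given $\mathcal F_t$ is at least $e^{-n_t}/(1+\lambda)$. By Lévy's zero-one law, $n_t\to\infty$ on survival, and then $|K_r|/r^{1/2}\to\infty$ by (2). But (5) gives $P(|K_r|\ge Ar^{1/2})\lesssim A^{-2/3}$ for all $A$.

***External field:*** By time reversal,
$$F(h)=E[1-e^{-h|K(0)|}],$$
the probability of reaching a sink of intensity $h$. It is concave, and $F(0+)=0$ by extinction. For $r=h^{-4/3+\eta}$, w.o.p. $|K_r|\le1/h$. Hence $F(h)\gtrsim h\chi_r$, and
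$$F(h)\ge h^{1/3+o(1)}.\tag{13}$$

For the converse we show that a larger response would suppress fluctuations and so force a mean-field exponent. This strategy is used in the undirected setting in [8]. Put $r_h=(F(h)/h)^2$. Integrating as in (2), we have for $L\ge1$
$$\int_0^LE\big[e^{-h|K_t|}n_t\big]\,dt\lesssim L^{1/2}E\int_{K(0)}e^{-h|K_u|}\,du=(Lr_h)^{1/2}.\tag{14}$$
For a time $\ell\ge1$, define
$$\varphi(x)=\frac1{x\ell}\int_0^\ell E[1-e^{-x\tilde n_t}]\,dt.$$
This function is convex, because $(1-e^{-xn})/x=\int_0^ne^{-xy}\,dy$.

**Lemma 6.** *Let $\ell$ and $L$ lie between fixed positive powers of $1/h$, with $\varepsilon=(\max(\ell,r_h)/L)^{1/2}\le1$. Then, for $F=F(h)$,*
$$|\varphi(F)-1|\le h^{o(1)}\Big[\Big(\frac{\ell}{r_h}\Big)^{1/2}+\ell^{-1/2}+\varepsilon^{1/2}+\Big(\frac{L^{3/4}}{\ell F}\Big)^{1/2}\Big].$$

*Proof.* Let $B$ now be the set of all times that reach a sink. It has density $F$. Restarting at time $t$ gives
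$$0\le F-E[1-e^{-H_t(B)}]\le h\chi_t+\rho_0(t)F.\tag{15}$$
After averaging over $t\in[0,\ell]$ and dividing by $F$, the right side gives the first two error terms, by (12). It remains to replace $H_t(B)$ by $F\tilde n_t$.

For every $t\le L$, the probability that $K(0)$ contains a sink while $K_L$ contains none is at most $FE[e^{-h|K_t|}n_t]$. By (14), it is therefore $\lesssim\varepsilon F$.

For $0\le d\le\ell$, put $W=\bar f(d)$ and $U=\int_{B\cap(0,\infty)}f(d+v)\,dv$. Let $U'$ be the part of this integral coming from points $v\le L$ that reach a sink in $[0,2L]$. Then $EU=WF$ and $E(U-U')\lesssim\varepsilon WF$.

Consider the backward forest of the sinks in $[0,2L]$. Two given points lie in different trees with probability at most $F^2$, by BK. W.o.p. every tree has mass at most $L^{3/4+o(1)}$. Since $f(d+v)\lesssim W/(1+d)$,
$$EU'^2\le(WF)^2+\frac{W^2F\,L^{3/4+o(1)}}{1+d}.$$
Expanding $E(U'-WF)^2$ now gives
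$$E|U-WF|\lesssim WF\Big[\varepsilon^{1/2}+\Big(\frac{L^{3/4+o(1)}}{(1+d)F}\Big)^{1/2}\Big].$$

The set $B\cap(t,\infty)$ is independent of $K_t$. Integrate the last bound against $\lambda\rho_0(t-d)\,dd$ and average over $t$:
$$\frac1\ell\int_0^\ell E|H_t(B)-F\tilde n_t|\,dt\lesssim\frac{F\chi_\ell}{\ell^{1/2}}\Big[\varepsilon^{1/2}+\Big(\frac{L^{3/4+o(1)}}{\ell F}\Big)^{1/2}\log\ell\Big].$$
Together with (12) and (15), this proves the lemma. ∎

Suppose now that $\sigma=\liminf_{h\to0}\log F(h)/\log h<1/3$. There is a sequence $h\to0$ along which
$$F(h)=h^{\sigma+o(1)},\qquad F(h)-F(h/2)\ge F(h)/\log^2h.\tag{16}$$
To find it, start from a sequence attaining the lower limit, and halve each term until the second condition holds. The sum of $1/\log^2(2^{-i}h)$ over $i\ge0$ is small. So $F$ loses at most a factor $2$ in the process, and the halving stops because $F(0+)=0$.

Fix $0<\eta<(1-3\sigma)/14$, and put
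$$h_1=h^{1-\eta},\qquad x_1=2F(h_1),\qquad \ell=(C_0x_1/h_1)^2,\qquad L=h^{-4\eta}r_h.$$
By Jensen's inequality and (2), $x_1\varphi(x_1)\le F(h_1)$. Thus $\varphi(x_1)\le1/2$.

The definition of $\sigma$ gives $1\le F(h_1)/F(h)\le h^{-\eta\sigma+o(1)}$. Consequently
$$h^{2\eta}\lesssim\ell/r_h\le h^{2\eta(1-\sigma)+o(1)},\qquad r_h=h^{-2(1-\sigma)+o(1)}.$$
It follows that $\varepsilon^{1/2}\le h^\eta$ and $\ell^{-1/2}\le h^\eta$, and that
$$\frac{L^{3/4}}{\ell F(h)}\le h^{(1-3\sigma)/2-5\eta+o(1)}\le h^{2\eta}.$$
Since $F(h/2)\ge F(h)/2$, Lemma 6 applies to both $h$ and $h/2$ with comparable errors:
$$|\varphi(F(h))-1|+|\varphi(F(h/2))-1|\le h^{\eta(1-\sigma)+o(1)}.$$

On the other hand, $\varphi$ drops by at least $1/4$ between $F(h)$ and $x_1$. Convexity and (16) then imply
$$\varphi(F(h/2))-\varphi(F(h))\ge\frac{F(h)-F(h/2)}{4x_1}\ge h^{\eta\sigma+o(1)}.$$
The last two displays force $\sigma\ge1/2$, a contradiction. With (13), this proves $F(h)=h^{1/3+o(1)}$.

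***Survival probability:*** Refs. [3,4] proposed that the bulk acts like a field $h\sim t^{-1/2}$. This can be proved up to constants.

For $u\le t$, survival to time $t$ requires either a sink in $K_u$, or no such sink and a particle present at time $u$. So
$$P_s(t)\le F(h)+E[e^{-h|K_u|}n_u].$$
Averaging over $u$ and using (14) with $h=t^{-1/2}$ gives $P_s(t)\lesssim F(t^{-1/2})$.

Conversely, put $h=\lambda\bar f(t)$, and let $K'$ be the cluster of $0$ built from arrows of length at most $t$. It emits a longer arrow with probability $q=E[1-e^{-h|K'|}]$, and this event implies survival to time $t$. If $K(0)$ contains a sink of intensity $h$, then $K'$ either contains a sink or emits a longer arrow. Hence $F(h)\le2q\le2P_s(t)$.

Therefore $P_s(t)$ is comparable to $F(t^{-1/2})=t^{-1/6+o(1)}$.

***Homogeneous initial state:*** Start with site $0$ occupied and independent Poisson numbers of walkers, of mean $\varrho>0$, on the bulk sites. By symmetry of the walk killed at $0$, their arrival times form a source of intensity $\frac12w\varrho\bar f(u)$. By time reversal, the boundary density at time $t$ equals
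$$1-E\Big[1_{\{t\notin K(0)\}}\exp\Big(-\frac{w\varrho}{2\lambda}\,\tilde n_t\Big)\Big].$$
This is exactly $P_s(t)$ when $\varrho=2\lambda/w$. By concavity it is comparable to $P_s(t)$ for every other $\varrho$. The proof of the theorem is complete. ∎

***Scaling picture:*** The anomalous survival exponent has a simple interpretation. A large cluster of duration $t$ has mass about $t^{3/4}$. But a cluster of mass $t^{1/2}$ is already likely to emit a walker that stays away for a time $t$. Survival is dominated by these smaller clusters, whose probability is $(t^{1/2})^{-1/3}=t^{-1/6}$. The number of particles averaged over surviving runs is $\langle N(t)\rangle/P_s(t)=t^{1/6+o(1)}$.

In summary, we have proved that the boundary contact process with free diffusion has $\alpha=1/2$, $\theta=0$ and $\delta=1/6$, with field response $h^{1/3}$. Mean-field theory therefore fails, and in this model $\delta$ does not depend on the diffusion constant. The proof uses independent excursions and exact time-reversal symmetry. It does not cover exclusion in the bulk or the discrete update rules simulated in [2–5], and it does not determine the off-critical exponents $\beta$ and $\nu_\parallel$.
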